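\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\bu}{\mathbf u}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\title{Finite-time blow-up for the two-dimensional compressible\\
Navier--Stokes equations and the linear threshold\\ for the bulk viscosity}
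\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Since the work of Vaigant and Kazhikhov in 1995, global strong solutions of
the two-dimensional barotropic Navier--Stokes equations with constant shear
viscosity and large data have been obtained by letting the bulk viscosity
grow like $\rho^\beta$. The admissible range has recently reached
$\beta=1$. We show that a growth condition is needed, and that the linear
one is the threshold. First, for every $\gamma>1$ there is a smooth bulk
viscosity, constant outside the density interval $[1,2]$, for which the
density of a strong solution in the disc becomes unbounded in finite time.
There is no external force, and the data have any prescribed finite
smoothness and arbitrarily small energy. The singularity is produced by an
infinite cascade of thin shells, each driving the next one through a light,
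temporarily incompressible layer. Second, the lower bound
$\lambda(\rho)\ge\rho^\beta$ guarantees global strong solvability for all
radial data if and only if $\beta\ge1$. For $\beta<1$ the counterexample is
a collapsing vacuum cavity. The viscosities in both examples are not
monotone. Constant bulk viscosity and the pure powers with $\beta<1$ are not
decided here.
\end{abstract}
\noindent\textbf{MSC (2020)}\quad 35Q30, 35B44, 76N10.\par
\noindent\textbf{Keywords}\quad Compressible Navier--Stokes equations,
finite-time blow-up, density-dependent bulk viscosity, radial symmetry, vacuum.

\tableofcontents

\section{Introduction and main results}
Let $\Omega$ be the unit disc in $\mathbb R^2$. We study the barotropic
compressible Navier--Stokes system
\begin{equation}\label{eq:NS}
\left\{
\begin{aligned}
&\rho_t+\dv(\rho\bu)=0,\\
&(\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla P
 =\mu\Delta\bu+\nabla\big((\mu+\lambda(\rho))\dv\bu\big)
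\end{aligned}\right.
\end{equation}
for the density $\rho$ and the velocity $\bu$. The shear viscosity $\mu$ is
a positive constant, and
\begin{equation}\label{eq:laws}
 P=\rho^\gamma,\quad\gamma>1,\qquad 0\le\lambda\in C^\infty([0,\infty)).
\end{equation}
The initial and boundary conditions are
\begin{equation}\label{eq:ibc}
 (\rho,\rho\bu)|_{t=0}=(\rho_0,\rho_0\bu_0),\qquad \bu|_{\partial\Omega}=0.
\end{equation}
We consider radial flows, for which $\rho$ depends only on $(|x|,t)$ and
$\bu=u(|x|,t)x/|x|$. For these flows the no-slip and the Navier-slip
conditions coincide.

For $\lambda=\rho^\beta$, Vaigant and Kazhikhov~\cite{VK} proved that large
data without vacuum generate global strong solutions when $\beta>3$.
Jiu--Wang--Xin~\cite{JWX} admitted vacuum, Huang--Li~\cite{HL} reached
$\beta>4/3$, and Fan--Li--Li~\cite{FLL} treated that range in bounded
domains with slip. Fan--Jiang--Li--L\"u~\cite{FJLL1,FJLL2} then covered a
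general class of laws, described by the structural condition
\begin{equation}\label{eq:structure}
 |\rho\lambda'(\rho)|\le C(1+\lambda(\rho))
\end{equation}
and by a growth condition that holds for all $\beta>1$. The case $\beta=1$
was settled by Fan--Huang--Lei~\cite{FHL} on the torus and by
Li--Liang--Ye~\cite{LLY} in the plane. For heat-conducting flows,
Lei--Song~\cite{LS1,LS2} allow laws slightly below the linear one, such as
$\rho/\log\log\rho$, and also a small power loss depending on the data.
Radial flows were treated by Huang--Su--Yan--Yu~\cite{HSYY} for $\beta>1$
and by Jiu--Zhang for $\beta\ge1$ (see \cite{LLY}).

In the opposite direction, Vaigant~\cite{V} gave a blow-up example driven by
an unbounded external force, and Xin~\cite{X} found an obstruction to global
smoothness in the whole space when the density has compact support.
Merle--Rapha\"el--Rodnianski--Szeftel~\cite{MRRS} constructed imploding
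viscous flows in three dimensions by perturbing self-similar Euler flows. We
know of no published example in which the density of an unforced strong
solution of \eqref{eq:NS}--\eqref{eq:laws} becomes unbounded. In
particular, the works above leave open whether $\lambda$ has to grow at
all, and whether the exponent $1$ reflects the equations or only the
estimates.

\subsection{Main theorems}
Fix $q>2$. By \emph{radial data} we mean a radial pair with
$0\le\rho_0\in W^{1,q}$, $\rho_0\not\equiv0$ and $\bu_0\in H^1_0$. A
\emph{strong solution} on $[0,T]$ is a solution in the class
\begin{equation}\label{eq:class}
\left\{
\begin{aligned}
&\rho\in C([0,T];W^{1,q}),\quad \rho_t\in L^\infty(0,T;L^2),\quad
 \rho\bu,\ \sqrt\rho\,\bu\in C([0,T];L^2),\\
&\bu\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2)\cap L^{(q+1)/q}(0,T;W^{2,q}),\\
&\sqrt t\,\bu\in L^2(0,T;W^{2,q}),\quad \sqrt t\,\bu_t\in L^2(0,T;H^1),\quad
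 \sqrt\rho\,\bu_t\in L^2(0,T;L^2).
\end{aligned}\right.
\end{equation}
Radial data generate a unique radial strong solution on a maximal interval
$[0,T_*)$; see Lemma~\ref{lem:local}. We say that it \emph{blows up} if
\begin{equation}\label{eq:blowup}
 T_*<\infty\qquad\text{and}\qquad
 \limsup_{t\uparrow T_*}\|\rho(t)\|_{L^\infty}=\infty .
\end{equation}

\begin{theorem}\label{thm:bounded}
Let $\mu>0$, $\lambda_0\ge0$, $\gamma>1$, and let $\ell\ge1$ be an integer.
There is a smooth function $b\ge0$, supported in $[1,2]$, with the following
property. For
\[
 \lambda(\rho)=\lambda_0+b(\rho)
\]
there are radial data $\rho_0\in C^\ell_c(\Omega)$,
$\bu_0\in C^\infty_c(\Omega)$ whose solution blows up. With $b$ fixed, the
initial energy and $T_*$ can be made arbitrarily small.
\end{theorem}

\begin{theorem}\label{thm:threshold}
Let $\mu>0$, $\gamma>1$ and $q>2$.
\begin{enumerate}
\item[\rm(i)] If $\liminf_{\rho\to\infty}\lambda(\rho)\rho^{-1}\log\rho>0$,
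then $T_*=\infty$ for all radial data.
\item[\rm(ii)] For every $\beta\in[0,1)$ there are a smooth $\lambda$, with
$\lambda(\rho)\ge\rho^\beta$ for all $\rho\ge0$, and radial data whose
solution blows up.
\end{enumerate}
Hence the condition $\lambda(\rho)\ge\rho^\beta$ guarantees global strong
solvability for all radial data if and only if $\beta\ge1$.
\end{theorem}

\begin{remark}
The law in Theorem~\ref{thm:bounded} satisfies \eqref{eq:structure}, so the
growth condition in \cite{FJLL1} cannot be dropped. It agrees with a
constant law both near vacuum and at large density. A proof of global
regularity for constant viscosities, if one exists, must therefore use a
property of the equations that is lost when $\lambda$ is changed on a
compact set of densities.
\end{remark}

\begin{remark}
The theorems do not decide the cases $\lambda\equiv\lambda_0$ and
$\lambda=\rho^\beta$, $0<\beta<1$. Both examples contain vacuum and use a
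law that is not monotone. The law in Theorem~\ref{thm:threshold}(ii) has a
sparse sequence of very high, narrow peaks and violates
\eqref{eq:structure}. Part (i) allows arbitrary peaks, so it is the lower
growth rate that separates the two parts.
\end{remark}

\subsection{Proof strategy}
We work with the \emph{impulse} $\Pi$, the time integral of the total
pressure $P-(2\mu+\lambda)\dv\bu$ along a particle path. As in the
one-dimensional theory of Kazhikhov and Shelukhin~\cite{KS}, the momentum
equation expresses differences of $\Pi$ through quantities controlled by the
energy. In both examples the time scales are so short that $\int P\,dt$ is
harmless, and the density of a particle is essentially a function of its
initial density and its impulse. A narrow peak of $\lambda$ makes the
particle incompressible while its impulse crosses a certain interval. Since
the viscosity primitive tends to $-\infty$ at vacuum, a very small initial
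density can postpone that interval as long as we wish.

For Theorem~\ref{thm:bounded}, thin heavy shells alternate with light
layers. A converging shell compresses the layer inside it until that layer
reaches the peak of $\lambda$. The layer then preserves its area and drives
the next shell inward at a much higher speed. After transmitting a fixed
impulse it leaves the peak, and the two shells separate. The fixed impulse
makes the cycle stable. Each cycle multiplies the density by a large number
$N$ and the time scale by $Ne^{-N}/2$, so no power law for the pressure can
stop it. The idea of focusing energy through alternating heavy and light
layers goes back to Zababakhin~\cite{Z2}. Blow-up through a mechanism that
reproduces itself at a smaller scale was realized by Tao~\cite{T} for an
averaged Navier--Stokes equation.

For Theorem~\ref{thm:threshold}(i), we show that the impulse gained at
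density $R$ is essentially at most $R$ times the dissipated energy. Part
(ii) shows that this bound is nearly attained by a planar, viscous version
of the cavity collapse studied by Rayleigh~\cite{Ra} and
Zababakhin~\cite{Z1}. An incompressible liquid of density $R$ and energy of
order one shrinks a vacuum cavity by a factor $e^{-cR}$. A film on the
cavity wall then receives an impulse of order $R$. If $\beta<1$, this is
enough to raise its density to $R^\alpha$ with $\alpha>1$, and the film
becomes the liquid of the next stage. Two maximum principles keep each
liquid inside its viscosity peak, and a shooting argument selects the
initial speed.

Section~\ref{sec:pre} contains the Lagrangian identities and the maximum
principles. Section~\ref{sec:upper} bounds the density under nearly linear
growth. Sections~\ref{sec:shell} and~\ref{sec:cavity}, which are independent
of each other, analyze the two constructions. The theorems are proved in
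Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}
Set $\nu=2\mu+\lambda$ and $G=\nu(\rho)\dv\bu-P$, and let a dot denote the
material derivative. For radial flows the momentum equation is
$\rho\dot\bu=\nabla G$.

We take the existence theory from \cite[Theorem~1.1]{FJLL1}, in the
following special case. Suppose that $\lambda\ge0$ is smooth and equals
$\rho^2$ for large $\rho$. Impose the slip condition $\bu\cdot n=0$,
$\operatorname{curl}\bu=-\bu\cdot\tau$, with the orientation of
\cite{FJLL1}. Then all data with $0\le\rho_0\in W^{1,q}$, positive mass,
$\bu_0\in H^1$ and $\bu_0\cdot n=0$ generate a unique global solution in the
class \eqref{eq:class}. With $\hat t=\min\{1,t\}$, it satisfies
\begin{equation}\label{eq:FJLL}
 \operatorname*{ess\,sup}_{t>0}\big(\|\rho\|_{L^\infty}+\|\bu\|_{H^1}^2
 +\hat t\|\sqrt\rho\,\dot\bu\|_{L^2}^2\big)
 +\int_0^\infty\big(\|\sqrt\rho\,\dot\bu\|_{L^2}^2
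 +\hat t\|\nabla\dot\bu\|_{L^2}^2\big)dt\le C,
\end{equation}
where $C$ depends on the data only through the mass,
$\|\rho_0\|_{L^\infty}$ and $\|\bu_0\|_{H^1}$.

\begin{lemma}\label{lem:local}
Under \eqref{eq:laws}, radial data generate a unique radial strong solution
on a maximal interval $[0,T_*)$. If $T_*<\infty$, then \eqref{eq:blowup}
holds. Let $T<T_*$, keep $\rho_0$ fixed, and let radial fields $\bu_0^j$
converge to $\bu_0$ in $H_0^1$. Then the corresponding solutions exist on
$[0,T]$ for large $j$, their densities and flow maps converge uniformly, and
their momenta converge in $C([0,T];L^2)$.
\end{lemma}
\begin{proof}
Given $L>\|\rho_0\|_{L^\infty}$, modify $\lambda$ on $(L,\infty)$ so that
the quoted theorem applies. By uniqueness the solution is invariant under
rotations and reflections, hence radial. It solves the original problem as
long as $\rho\le L$. Conversely, every radial strong solution on a compact
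time interval solves a modified problem. Letting $L\to\infty$ proves the
first two assertions.

For the last one, fix $L$ larger than the supremum of $\rho$ on $[0,T]$ and
consider the modified problem. By \eqref{eq:FJLL} and interpolation, $G^j$
is bounded in $L^{(q+1)/q}(0,T;W^{1,q})$, and $\sqrt t\,G^j$ is bounded in
$L^2(0,T;W^{1,q})$. Radial fields satisfy
$\|\nabla\bu\|_{L^\infty}\le C\|\dv\bu\|_{L^\infty}$. Differentiating
$\dot\rho=-\rho(G+P)/\nu(\rho)$ therefore bounds $\rho^j$ in
$L^\infty(0,T;W^{1,q})$, and the other bounds in \eqref{eq:class} follow.
The Aubin--Lions lemma and uniqueness give the convergence. In particular
$\rho^j<L$ for large $j$.
\end{proof}

Replacing $(\rho,\bu)(x,t)$ by $(\rho,\bu/\nu_0)(x,t/\nu_0)$ divides $\nu$
by $\nu_0$ and $P$ by $\nu_0^2$. Until Section~\ref{sec:proof} we therefore
assume
\[
 \nu\ge1,\qquad P=c_P\rho^\gamma\quad\text{with a fixed }c_P>0 .
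\]
Label a particle by the square $\xi\in[0,1]$ of its initial radius, and let
$r(\xi,t)$ be its radius at time $t$. From now on time derivatives are taken
at fixed $\xi$. Put
\[
 s=r^2,\qquad v=-r_t,\qquad U=-s_t=2rv,\qquad J=s_\xi,\qquad
 dm=\tfrac12\rho_0\,d\xi=\tfrac12\rho\,ds .
\]
We call $ds=J\,d\xi$ the area and $dm$ the mass. The equations become
\begin{equation}\label{eq:lag}
 \rho J=\rho_0,\qquad U_\xi=-J\dv\bu,\qquad G_\xi=-\frac{\rho_0v_t}{2r},
 \qquad U|_{\xi=0}=U|_{\xi=1}=0 .
\end{equation}
Define the viscosity primitive and the impulses by
\[
 \theta(\rho)=\int_1^\rho\frac{\nu(z)}z\,dz,\qquad
 \Pi=-\int_0^tG\,d\tau,\qquad I=\Pi-\int_0^tP\,d\tau .
\]
For a set $E$ of labels let
\[
 \cM_E=\int_E\frac{dm}s,\quad \cP_E=\int_E\frac vr\,dm,\quad
 \cA_E=\cP_E(0)+\int_0^t\!\!\int_E\frac{v^2}s\,dm\,d\tau,\quad
 D_E=\int_E\nu(\dv\bu)^2ds .
\]
If $v\ge0$ initially, as in both constructions, then $\cA_E\ge0$.

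\begin{lemma}\label{lem:identities}
Where $\rho_0>0$ we have $\theta(\rho)=\theta(\rho_0)+I$. If $\nu=1$ on
$[0,1]$ and $h(\rho)=\int_0^\rho(\nu(z)-1)z^{-1}dz$, then everywhere
\begin{equation}\label{eq:J}
 J=e^{-I+h(\rho)-h(\rho_0)},\qquad e^{-I_+}\le J\le\rho_0+e^{-I}.
\end{equation}
For $0\le\xi<\xi'\le1$ and $E\subset(0,\xi')$,
\begin{gather}
 \Pi(\xi',t)-\Pi(\xi,t)=\cP_{(\xi,\xi')}-\cA_{(\xi,\xi')},\label{eq:impulse}\\
 |U(\xi')-U(\xi)|^2\le D_{(\xi,\xi')}\int_\xi^{\xi'}\frac{ds}\nu,\qquad
 v(\xi')^2\le D_{(0,\xi')},\qquad
 \int_0^{\xi'}\frac{U^2}{s^2}\,ds\le4D_{(0,\xi')},\label{eq:U}\\
 \cP_E^2\le\cM_E\int_Ev^2dm,\qquad 0\le\cA_E'\le\cM_ED_{(0,\xi')}.\label{eq:light}
\end{gather}
For every Lipschitz function $\chi(\xi)$,
\begin{equation}\label{eq:energy}
 \frac d{dt}\Big(\int\chi^2v^2dm+\int\frac{\chi^2P}{\gamma-1}\,ds\Big)
 +\int\chi^2\nu(\dv\bu)^2ds=\int GU\,d(\chi^2).
\end{equation}
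\end{lemma}
\begin{proof}
We have $I_t=-\nu\dv\bu=\theta(\rho)_t$ and $J_t=J\dv\bu$. This gives the
formulas for $\theta$ and $J$. If $I\ge0$, then $\rho\ge\rho_0$ and
$J\ge e^{-I}$. If $I<0$, then $J\ge1$. Moreover $J\le\rho_0$ where
$\rho\ge1$, and $J\le e^{-I}$ where $\rho<1$. Identity \eqref{eq:impulse}
follows by integrating the third equation in \eqref{eq:lag} and using
$v_t/r=(v/r)_t-v^2/s$. The inequalities \eqref{eq:U} and \eqref{eq:light}
are those of Cauchy--Schwarz and Hardy. Multiplying the same equation by
$\chi^2U$ gives \eqref{eq:energy}.
\end{proof}

We write $\cM(\xi,t)$, $\cP(\xi,t)$, $\cA(\xi,t)$ for the quantities of the
set $E=(\xi,1)$, and $\Pi_b(t)=\Pi(1,t)$.

\begin{lemma}\label{lem:max}
{\rm(a)} The function $F=\Pi_b-\cP(\xi,t)=\Pi-\cA(\xi,t)$ satisfies
\[
 \max_\xi F(\xi,t)\le\max_\xi F(\xi,t_0)+\int_{t_0}^t\|P\|_{L^\infty}d\tau
 \qquad(t\ge t_0).
\]
{\rm(b)} Suppose that $\rho_0=0$ near the origin. For a constant $w>0$, the
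function $Z=\cP(\xi,t)-\frac w2\cM(\xi,t)-\Pi_b$ satisfies
\[
 \max_\xi Z(\xi,t)\le\max\Big\{\max_\xi Z(\xi,t_0),\ \sup_{[t_0,t]}|\Pi_b|\Big\}
 +\int_{t_0}^t\!\!\int\frac{(U^2-2wU)_+}{4s^2}\,dm\,d\tau .
\]
\end{lemma}
\begin{proof}
Both functions belong to $W^{1,1}(0,T;C([0,1]))$. Their maxima are thus
absolutely continuous. For almost every $t$, the derivative of the maximum
equals the time derivative at every maximum point, and $\dv\bu(\cdot,t)$ is
continuous. Fix such a time, and let $[\xi_1,\xi_2]$ be a component of the
set of maximum points.

(a) We have $F_\xi=\rho_0U/(4s)$ and $F_t\le P-\nu\dv\bu$. Either
$\xi_1=0$, where $U=0$, or $U>0$ at points converging to $\xi_1$ from the
left. Either $\xi_2=1$, where $U=0$, or $U<0$ at points converging to
$\xi_2$ from the right. By the mean value theorem and continuity,
$U_\xi\le0$ at some point of $[\xi_1,\xi_2]$. There $F_t\le P$.

(b) Here
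\[
 Z_\xi=-\frac{\rho_0(U-w)}{4s},\qquad
 Z_t=G+\int_\xi^1\frac{U^2-2wU}{4s^2}\,dm .
\]
If $\max Z>|\Pi_b|$, then $\xi_2<1$, and $U>w$ at points converging to
$\xi_2$ from the right. Either $\xi_1=0$, where $U<w$, or $U<w$ at points
converging to $\xi_1$ from the left. Hence $U_\xi\ge0$, and so $G\le0$, at
some point of $[\xi_1,\xi_2]$.
\end{proof}

\section{A priori estimates (I): nearly linear growth bounds the density}\label{sec:upper}
\begin{proposition}\label{prop:upper}
Under the hypothesis of Theorem~\ref{thm:threshold}{\rm(i)}, the density is
bounded on $[0,\min\{T,T_*\})$ for every finite $T$.
\end{proposition}
\begin{proof}
Let $D=D_{(0,1)}$ and
$R(t)=\max\{e^2,\sup_{\tau\le t}\|\rho(\tau)\|_{L^\infty}\}$. By
\eqref{eq:energy} with $\chi=1$, the quantities $\int v^2dm$, $\int P\,ds$
and $\int D\,dt$ are bounded. Fix $t$ and write $R=R(t)$. If
$t\ge R^{-\gamma}$, choose $t_0\in[t-R^{-\gamma},t]$ with
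$D(t_0)\le CR^\gamma$. Splitting the integral at $r=R^{-1-\gamma}$ and using
\eqref{eq:U}, we get
\[
 \sup_\xi|\cP(\xi,t_0)|\le\int_0^1\rho|v|\,dr
 \le R^{-\gamma}\sqrt{D(t_0)}+C\sqrt{R\log R}\le C\sqrt{R\log R}.
\]
If $t<R^{-\gamma}$, the same bound holds with $t_0=0$.

Next, $\int\rho(t_0)^{\gamma-1}dm\le C$, $\int\rho_0^{-1}dm\le1$ and
$\int\!\int_0^tP\,d\tau\,dm\le C\int_0^tR\,d\tau$. By Chebyshev's inequality
there is a label $\xi_0$ at which $\rho(t_0)\le C$, $\rho_0\ge1/C$ and
$\int_0^tP\,d\tau\le C\int_0^tR\,d\tau$. At that label
$\Pi(\xi_0,t_0)\le C+C\int_0^tR\,d\tau$. Since $\cA\ge-C$,
\eqref{eq:impulse} gives
\[
 \max_\xi F(\xi,t_0)\le C\sqrt{R\log R}+C\int_0^tR\,d\tau .
\]
By Lemma~\ref{lem:max}(a), this bound also holds at time $t$. Hardy's
inequality gives $\cA(\xi,t)\le C+C\int_0^tRD\,d\tau$. Since
$\theta(\rho)\le\theta(\rho_0)+F+\cA$, we conclude that
\[
 \theta(R(t))\le C\sqrt{R(t)\log R(t)}+C\int_0^t(1+D)R\,d\tau .
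\]
The hypothesis implies $\theta(R)\ge cY$ with $Y=R/\log R$. Hence
$Y\le C+C\int_0^t(1+D)Y\log Y\,d\tau$, and $Y$ is bounded by Osgood's lemma.
\end{proof}

\section{A priori estimates (II): a cascade of shells}\label{sec:shell}
\subsection{The viscosity, the data and the induction}
There are four parameters, chosen in this order: $N$ large, $\eta$ small,
$R_0$ large, $\delta$ small. We write $o(1)$ for a quantity that tends to
zero as $N\to\infty$. We write $\zeta$ for a \emph{negligible} quantity,
that is, one which the later choices make smaller in absolute value than any
prescribed positive function of $N$. All bounds are uniform in the index $k$
below. Constants $C$ do not depend on the four parameters unless a subscript
says so.

Put $\Theta=N^2$. Choose a smooth $\varrho:\mathbb R\to(0,\infty)$ with
$0<(\log\varrho)'\le1$ and
\begin{gather*}
 \varrho(i)=e^i\ \ (i\le0),\qquad (\log\varrho)'\le e^{-10N}\ \text{on }[1,\Theta-1],\\
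 (\log\varrho)'=1\ \text{on }[\Theta,\infty),\qquad\varrho(\Theta)\le1+e^{-2N}.
\end{gather*}
Define $\nu$ by $\nu(\varrho(i))=1/(\log\varrho)'(i)$. Then
$\theta=\varrho^{-1}$, the function $\nu-1\ge0$ is supported in $[1,2]$, and
$0\le h\le\Theta$.

For $k\ge0$ set
\[
 \xi_k=2^{-k}\delta,\quad \xi_k^+=(1+\eta)\xi_k,\quad
 V_k=\xi_{k+1}e^{-kN-2},\quad R_k=N^kR_0,\quad m_k=R_kV_k .
\]
The $k$th \emph{shell} is $\cS_k=[\xi_k,\xi_k^+]$, and the $k$th
\emph{layer} is $\cL_k=[\xi_{k+1}^+,\xi_k]$. Let $\rho_0=e^{-kN-2}$ on
$\cL_k$, and $\rho_0=0$ at $\xi=0$ and for $\xi\ge\xi_0^+$. On $\cS_k$, join
the two neighboring values by a rescaled fixed smooth step, and add a
positive multiple of a rescaled fixed bump so that $\cS_k$ has mass $m_k$.
On $\cS_k\cup\cL_k$ we then have
\[
 |\partial_\xi^j\rho_0|\le C_{j,N,\eta}R_ke^{-kN}\xi_k^{-j}.
\]
Hence $\rho_0\in C_c^\ell(\Omega)$ once $2^{\ell+1}Ne^{-N}<1$. Take
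$\bu_0\in C_c^\infty(\Omega)$ radial and equal to a negative multiple of $x$
for $|x|\le1/2$. The multiple is fixed in Lemma~\ref{lem:start}.

\emph{Units of generation $k$.} Measure $\xi$ and $s$ in units of $V_k$, and
mass and time in units of $m_k$. Multiply $G$ and $P$ by $m_k$, and leave
$\rho$ and $\nu$ unchanged. Then $J$, $\Pi$, $I$, $\cP$ and $\cA$ are
unchanged, energies are multiplied by $R_k$, and
Lemma~\ref{lem:identities} keeps its form. In these units $V_{k+1}$ and
$m_{k+1}$ become
\[
 \omega=\tfrac12e^{-N}\qquad\text{and}\qquad\fm=N\omega .
\]
The layer $\cL_k$ has mass at most $1/R_k$, and at a uniform density $\rho$
its area is $(1-\eta)/\rho$. Let $X$ and $Y$ be the averages of $r$, with
respect to $dm$, over $\cS_k$ and $\cS_{k+1}$. They are $C^1$ functions of
time. In this section $D=D_{(0,\xi_k^+)}$. Put
\[
 \zeta_j=C_NR_j^{-1}+C_{N,\eta}R_j^\gamma m_j ,
\]
with constants large enough for the proofs below. Since
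$N^{\gamma+1}e^{-N}<1$, the sum $\sum_j\zeta_j$ is negligible.

Given a time $t_k$, let $T_k$ be the smaller of $t_k+m_k$ and the first time
after $t_k$ at which $s(\xi_k^+,\cdot)=V_k/4$. We say that $(H_k)$ holds if
there is $t_k\le\sum_{j<k}m_j$ such that, in the units of generation $k$,
\begin{gather}
 3\le X(t_k)\le4,\qquad N^3\le a:=-X'(t_k)\le4N^3,\qquad
 \Pi(\cdot,t_k)\le kN+2\ \text{ on }[0,\xi_k],\label{eq:H1}\\
 \sup_{[t_k,T_k]}\int_0^{\xi_k^+}v^2dm+\int_{t_k}^{T_k}D\,dt\le N^7,\qquad
 \sup_{[t_k,T_k]}|\Pi(\xi_k^+,\cdot)-kN|\le2\Theta,\label{eq:H2}\\
 \begin{gathered}
 \cA_{(0,\xi_j)}(t_k)\le2^{k-j}e^{-N/2}\quad(j\ge k),\\
 \sum_{j\ge k}\cA_{\cL_j}(t_k)+\int_0^{t_k}\sup_{[0,\xi_k^+]}P\,dt
 \le\zeta_0+\sum_{j<k}\zeta_j .
 \end{gathered}\label{eq:H3}
\end{gather}

\begin{proposition}\label{prop:cascade}
If $T_*>2m_0$, then $(H_k)$ holds for every $k\ge0$.
\end{proposition}

Note that $\sum_jm_j<2m_0$. We assume $T_*>2m_0$ for the rest of the section.

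\begin{lemma}\label{lem:start}
The initial speed can be chosen so that $(H_0)$ holds with $t_0=0$ and the
initial energy, in the original units, is at most $CN^6/R_0$.
\end{lemma}
\begin{proof}
We have $X(0)=\sqrt2\,e+\zeta$. Choose the multiple in $\bu_0$ so that
$a=2N^3$. In the units of generation $0$, we then have $v/r\le N^3$ on the
support of $\rho_0$, and $(0,\xi_j)$ has mass at most $3\fm^{j+1}$. This
gives \eqref{eq:H1} and \eqref{eq:H3}. The total energy in \eqref{eq:energy}
is at most $5N^6$, which gives the first part of \eqref{eq:H2}. By
\eqref{eq:U}, $s(\xi_0^+,t)\le CN^6V_0$ in the original units for
$t\le m_0$. In the exterior vacuum $\Pi$ does not depend on $\xi$, and
$J=e^{-\Pi}$. Thus
$\Pi(\xi_0^+,t)=\log[(1-\xi_0^+)/(1-s(\xi_0^+,t))]$ is negligible.
\end{proof}

\subsection{Reduction to two shells}
Assume $(H_k)$ and use the units of generation $k$. Define
\[
 i(t)=\Pi(\xi_k,t)-kN-2,\qquad W=X^2-Y^2,\qquad A=\cA_{\cS_{k+1}} .
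\]
By \eqref{eq:H1} and \eqref{eq:J}, $Y(t_k)\ge1$.

\begin{lemma}\label{lem:reduce}
The following hold for $t\in[t_k,T_k]$ as long as $Y\ge3\sqrt\omega$.

{\rm(a)} On $[0,\xi_{k+1}]$ we have
$\Pi=kN+2+\log Y^{-2}+o(1)\le(k+1)N+1$. The bounds \eqref{eq:H3} hold with
$(k,t_k)$ replaced by $(k+1,t)$.

{\rm(b)} $\theta(\rho)=i+\zeta$ on $\cL_k$, and $W=1/\varrho(i)+\zeta$.

{\rm(c)} Let $\cS$ be $\cS_k$ or $\cS_{k+1}$, with mass $M$, mean radius
$\bar r$ and mean speed $\bar v=-\bar r'$. Let $\Delta$ be the value of
$\Pi$ at its outer end minus the value at its inner end. Then
$|r-\bar r|\le\zeta$ and $|v-\bar v|\le\zeta\sqrt D$ on $\cS$. For
$t_k\le t'\le t$,
\begin{equation}\label{eq:shell}
 M\big(\bar v(t)-\bar v(t')\big)=\bar r(t)\big(\Delta(t)-\Delta(t')\big)
 +\int_{t'}^t\big(\Delta-\Delta(t')\big)\bar v\,d\tau+\zeta .
\end{equation}

{\rm(d)} For $\cS_{k+1}$,
\begin{equation}\label{eq:inner}
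 \frac{\fm\bar v}Y=\Delta+A+\zeta,\qquad \Delta=i-\log Y^{-2}+o(1),\qquad
 A=\int_{t_k}^t\frac{\fm\bar v^2}{Y^2}\,d\tau+o(1).
\end{equation}
\end{lemma}
\begin{proof}
By continuity and \eqref{eq:H1} we may assume that $\Pi\le(k+1)N+2$ on
$[0,\xi_{k+1}]$, since (a) improves this bound. Then \eqref{eq:J} gives
$s\ge\omega\xi/\xi_{k+1}$ there, and $\rho\le1$ on $\cL_j$ for $j>k$. The
set $\cL_j\cup\cS_{j+1}$ has mass at most $2\fm^{j+1-k}$. Therefore
\[
 \cM_{(0,\xi_j)}\le CN^2e^{-N}2^{k-j}\quad(j>k),\qquad
 \sum_{j\ge k}\cM_{\cL_j}\le\frac{C_N}{R_k},\qquad\cM_{(0,\xi_k^+)}\le C_N .
\]
By \eqref{eq:light} and \eqref{eq:H2}, $|\cP_E|\le C_N$ for all
$E\subset(0,\xi_k^+)$. Use \eqref{eq:impulse} and $\cA_E\ge0$, comparing with
$\xi=0$ for the upper bound and with $\xi_k^+$ for the lower bound. We get
$|\Pi-kN|\le C_N$ on $[0,\xi_k^+]$. Hence $\rho\le C_{N,\eta}R_k$ there, and
the rescaled pressure is at most $C_{N,\eta}R_k^\gamma m_k$. Together with
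\eqref{eq:light}, these bounds prove the second assertion of (a).

It follows that $I=\Pi+\zeta$ and $J\le C_Ne^{-kN}$ on $[0,\xi_k^+]$. The
shells $\cS_j$, $j\ge k$, therefore have total area at most $C_N\eta$, which
is negligible. By \eqref{eq:impulse}, \eqref{eq:light} and \eqref{eq:H3},
the oscillation of $\Pi$ is $o(1)$ on $[0,\xi_{k+1}]$ and negligible on
$\cL_k$. On the layers $\cL_j$, $j>k$, we have $J=e^{-I}$, so
\[
 Y^2=(1+o(1))\exp\big(kN+2-\Pi(\xi_{k+1},t)\big).
\]
Since $Y^2\ge\frac92e^{-N}$, this completes (a). Part (b) follows from
$\theta(\rho_0)=-kN-2$ on $\cL_k$.

On either shell $s\ge\omega$, so the negligible area and \eqref{eq:U} give
the first two bounds in (c). Since $\Delta'=\int_\cS(v_t/r)\,dm$,
\[
 M\bar v'-\bar r\Delta'
 =\frac d{dt}\int_\cS\Big(1-\frac{\bar r}r\Big)v\,dm
 +\int_\cS v\,\frac{\bar rv-r\bar v}{r^2}\,dm .
\]
By \eqref{eq:H2}, the time integral of the right side is negligible.
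Integrating $\bar r\Delta'$ by parts gives \eqref{eq:shell}. Finally, (d)
follows from \eqref{eq:impulse}, \eqref{eq:H3} and (a)--(c).
\end{proof}

We record two consequences. The function $\varrho$ is strictly increasing
and depends only on $N$, so (b) implies
\begin{equation}\label{eq:monotone}
 W(t_2)<W(t_1)\qquad\text{whenever}\quad 0\le i(t_1)=i(t_2)-1\le\Theta .
\end{equation}
Next, as long as $|i|\le2\Theta$, the outer shell has $|\Delta|\le5\Theta$.
While $X'<0$, \eqref{eq:shell} then gives
$|X'+a|\le10\Theta X(t_k)+\zeta$. Since $a\ge N\Theta$, continuity yields
\begin{equation}\label{eq:outer}
 X'=-(1+o(1))a\qquad\text{as long as }|i|\le2\Theta .
\end{equation}

\subsection{Transfer of the motion and separation of the shells}
From here on $\bar v$ and $\Delta$ refer to the inner shell. Put
\[
 \sigma=\frac{\fm a}{2\Theta},\qquad\text{so that}\qquad
 \tfrac12N^2\omega\le\sigma\le2N^2\omega .
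\]

\begin{lemma}\label{lem:transfer}
The radius $Y$ reaches $3\sqrt\omega$ before $T_k$, within time $CN^{-3}$.
While it decreases from $4\sqrt\omega$ to $3\sqrt\omega$, we have
$|i|\le\Theta+1$ and
\begin{equation}\label{eq:transfer}
 \tfrac74-o(1)\le\frac{\fm\bar v}{\Theta\sqrt\sigma}\le2+o(1),\qquad
 1-o(1)\le X^2\le1-\tfrac12\sigma .
\end{equation}
\end{lemma}
\begin{proof}
In each of the following phases we shall have $|i|\le\Theta+1$ and
$X\ge1-o(1)$. Thus \eqref{eq:outer} applies, the elapsed time is at most
$CN^{-3}$, and $T_k$ is not reached.

\emph{Phase 1: the inner shell is passive.} While $Y^2\ge e^{-N/2}$, we have
$\cM_{\cS_{k+1}}\le Ne^{-N/2}$. By \eqref{eq:light} and \eqref{eq:H3},
$\Delta$ and $A$ are $o(1)$. Hence $i=\log Y^{-2}+o(1)\in[-3,N]$, and
$W\ge1-o(1)$. Since $X$ decreases, the phase ends with $Y^2=e^{-N/2}$,
$i=N/2+o(1)$ and $X=1+o(1)$.

\emph{Phase 2: the layer is incompressible.} Continue while
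$2\le i\le\Theta-2$ and $Y^2\ge\sigma/2$. Then $\nu\ge e^{10N}$ on $\cL_k$.
By Lemma~\ref{lem:reduce}(c), $W'$ differs from $U(\xi_{k+1}^+)-U(\xi_k)$ by
at most $\zeta\sqrt D$. Lemma~\ref{lem:reduce}(b) and \eqref{eq:U} give, on
this phase,
\[
 W=1+O(e^{-2N}),\qquad\int|W'|^2dt\le e^{-9N}.
\]
The function $z=X^2-1$ satisfies $z=(1+o(1))Y^2$ and $z'=-(2+o(1))a$. Since
$2Y\bar v=W'-z'$, the last formula in \eqref{eq:inner} yields
\begin{equation}\label{eq:A}
 A=(1+o(1))\frac{\fm a}2\int\frac{-z'}{z^2}\,dt+o(1)
  =(1+o(1))\frac{\Theta\sigma}{Y^2}+o(1).
\end{equation}
Inserting this into the first formula in \eqref{eq:inner}, we find
\begin{equation}\label{eq:Wprime}
 \frac{\fm W'}{2Y^2}=i-\log Y^{-2}-(1+o(1))\frac{\Theta\sigma}{Y^2}+o(1).
\end{equation}
If $i\le3$, the right side is negative. By \eqref{eq:monotone}, $i$ cannot
descend from $3$ to $2$.

Fix $\kappa\in(0,1/8)$. If $z\le(1-\kappa)\sigma$ and $N$ is large, then
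\eqref{eq:Wprime} gives $W'\le-\kappa a/4$. If $z$ reached
$(1-2\kappa)\sigma$, then $W$ would drop by at least
$c\kappa^2\sigma\gg e^{-2N}$, which is impossible. Hence
$Y^2\ge(1-o(1))\sigma$ throughout the phase.

The phase therefore ends at a time $t'$ with $i(t')=\Theta-2$. By
\eqref{eq:monotone}, $W'<0$ at some time during the last ascent of $i$ from
$\Theta-3$. At that time \eqref{eq:Wprime} gives $Y^2\le(1+o(1))\sigma$.
Since $z$ decreases, \eqref{eq:inner} and \eqref{eq:A} now give
\[
 Y(t')^2=(1+o(1))\sigma,\qquad\Delta(t')=(1+o(1))\Theta,\qquad
 \fm\bar v(t')=(2+o(1))\Theta\sqrt\sigma .
\]

\emph{Phase 3: free flight.} Continue while
$\frac34\Theta\le i\le\Theta+1$ and $Y\ge3\sqrt\omega$. Then
$\Delta=i+O(N)$. Thus $\bar v>0$ by \eqref{eq:inner}, and
\[
 -(\tfrac14+o(1))\Theta\le\Delta-\Delta(t')\le o(\Theta).
\]
Since $Y(t)+\int_{t'}^t\bar v\,d\tau=Y(t')$, formula \eqref{eq:shell} gives
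the first part of \eqref{eq:transfer} throughout the phase. Its duration is
thus at most $\fm/\Theta$. Hence $X^2$ and $W$ are $1+O(\sigma)$, and
$i\le\Theta+o(1)$.

Suppose that $i$ reaches $\frac34\Theta$. By \eqref{eq:monotone} there is a
time at which $i\le\frac34\Theta+1$ and $W'>0$. At that time
\eqref{eq:outer} and \eqref{eq:shell} give
\[
 (2-o(1))\frac{\Theta\sigma}Y\le\fm\bar v
 \le(2+o(1))\Theta\sqrt\sigma-\tfrac14\Theta Y .
\]
This is impossible for $Y\le(1+o(1))\sqrt\sigma$. The phase therefore ends
with $Y=3\sqrt\omega$. To reach $4\sqrt\omega=o(\sqrt\sigma)$ takes time at
least $(1-o(1))\fm/(2\Theta)$. In that time $X^2$ decreases from
$1+(1+o(1))\sigma$ by at least $(2-o(1))\sigma$. This proves the second part
of \eqref{eq:transfer}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cascade}]
By Lemma~\ref{lem:start} it suffices to deduce $(H_{k+1})$ from $(H_k)$.

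\emph{Choice of $t_{k+1}$.} The passage of $Y$ from $4\sqrt\omega$ to
$3\sqrt\omega$ lasts at least $c\fm N^{-3}$. Choose $t_{k+1}$ in it with
$D(t_{k+1})\le CN^{10}/\fm$. In the units of generation $k+1$, the speed of
$\cS_{k+1}$ is $a_+=\fm\bar v/\sqrt\omega$. By \eqref{eq:transfer},
\[
 (\tfrac74-o(1))\sqrt{N^3a/2}\le a_+\le(2+o(1))\sqrt{N^3a/2}.
\]
Thus $a\in[N^3,4N^3]$ implies $a_+\in[N^3,4N^3]$. With
Lemma~\ref{lem:reduce}(a), this proves \eqref{eq:H1} and \eqref{eq:H3} for
$k+1$. In the units of generation $k$ we also have, at time $t_{k+1}$,
\begin{equation}\label{eq:newenergy}
 \int_0^{\xi_k}v^2dm+\int_0^{\xi_k}P\,ds
 \le2\fm\bar v^2+(\zeta+C\fm^2)D+\zeta\le CN^5,
\end{equation}
because $\fm\bar v^2=a_+^2/N$.

\emph{The layer stays beyond the peak.} Consider
$t_{k+1}\le t\le\min\{T_k,T_{k+1}\}$, as long as $|i|\le2\Theta$. Here
$s\ge\omega/4$ on $\cL_k\cup\cS_k$. So $\cM_{\cL_k}$ is negligible and
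$\cM_{\cS_k}\le C_N$. Comparing with the labels $\xi_k$ and $\xi_k^+$ gives
$|\Pi-kN|\le C_N$ on these two sets. The proof of Lemma~\ref{lem:reduce}
thus still applies to them. We obtain \eqref{eq:outer}, the relation
$\theta(\rho)=i+\zeta$ on $\cL_k$, and
\[
 X^2-s(\xi_{k+1}^+,t)=1/\varrho(i)+\zeta .
\]
The interval has length at most $\fm$. By \eqref{eq:U} and \eqref{eq:H2},
\begin{equation}\label{eq:small}
 s(\xi_{k+1}^+,t)\le C(\omega+\fm N^7)\le e^{-N/2}.
\end{equation}
Together with \eqref{eq:transfer} and \eqref{eq:outer}, this gives
$1-o(1)\le1/\varrho(i)\le1-\sigma/3$. Hence
$\Theta+\sigma/4\le i\le\Theta+1$. It follows that $T_{k+1}<T_k$, and that
on all of $[t_{k+1},T_{k+1}]$
\[
 \nu(\rho)=1\ \text{ and }\ \rho=1+o(1)\ \text{ on }\cL_k,\qquad
 |\Pi(\xi_{k+1}^+,t)-(k+1)N|\le2\Theta .
\]

\emph{Local energy.} On $\cL_k$ put $y=(\xi-\xi_{k+1}^+)/|\cL_k|$ and
$\chi=\min\{1,\frac2N\log\frac1y\}$. Extend $\chi$ by $1$ inside and by $0$
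outside. We have $ds/dy=1+o(1)$, and $\chi$ varies only where
$y\ge e^{-N/2}$. By \eqref{eq:small}, $s\le3y$ there, so
$|\partial_s\chi|\le C/(Ns)$. Since $\nu=1$ on $\cL_k$, Hardy's inequality
gives
\[
 \int GU\,d(\chi^2)\le\frac12\int\chi^2(\dv\bu)^2ds+\zeta+CN^{-2}D .
\]
Integrate \eqref{eq:energy}, using \eqref{eq:newenergy} and \eqref{eq:H2}:
\[
 \sup_{[t_{k+1},T_{k+1}]}\int_0^{\xi_{k+1}^+}v^2dm
 +\int_{t_{k+1}}^{T_{k+1}}D_{(0,\xi_{k+1}^+)}\,dt\le CN^5 .
\]
In the units of generation $k+1$ the right side becomes $CN^6\le N^7$. This
proves \eqref{eq:H2} for $k+1$.
\end{proof}

\section{A priori estimates (III): collapse of a cavity}\label{sec:cavity}
\subsection{The viscosity and the data}
The notation of this section is independent of Section~\ref{sec:shell}. Fix
$\beta\in[1/2,1)$, and choose $\alpha\in(1,5/4)$ with $\alpha\beta<1$. Put
$\eps=1/(50q)$ and $B=4/\eps$. For a large number $p_0$ set
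\[
 p_k=p_0^{\alpha^k},\qquad R_k=B^{2k}p_{k+1},\qquad
 a_k=(\tfrac12+4\eps)p_k,\qquad b_k=(\tfrac12+3\eps)p_{k+1}.
\]
Constants $c,C>0$ are independent of $p_0$ and $k$. The symbol $o(1)$ refers
to $p_0\to\infty$, uniformly in $k$. Note that $B^{k+1}=p_k^{o(1)}$.

Choose a smooth $\nu$ such that
\begin{equation}\label{eq:peaks}
\begin{gathered}
 \nu=1\ \text{on }[0,1],\qquad\nu(\rho)\ge\max\{1,\rho^\beta/2\},\\
 \theta(R_k)=a_k,\qquad
 \nu=e^{3p_{k+1}}\ \text{ where }a_k\le\theta\le b_k .
\end{gathered}
\end{equation}
This is possible because $\int_1^{R_k}\rho^{\beta-1}d\rho=o(p_k)$, whereas
$\theta$ has to increase by $a_0$ before the first peak and by
$a_k-b_{k-1}=\eps p_k$ between peaks. On the $k$th peak,
$\rho=R_k(1+O(e^{-2p_{k+1}}))$.

The labels $0\le\xi\le e^{-2p_0}$ form the \emph{cavity}, where $\rho_0=0$.
Outside it we place adjacent intervals, ordered from the outside inward as
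joint $0$, layer $0$, joint $1$, layer $1$, and so on. They accumulate at the
cavity. Beyond joint $0$ we set $\rho_0=0$.

Layer $k$ is parametrized by an \emph{index} $y\in[p_k,p_{k+1})$ that
increases inward. It is defined by
\begin{equation}\label{eq:layers}
 \theta(\rho_0)=2p_0+a_k+\eps p_k-y,\qquad dm=\tfrac12R_ke^{-y}|dy| .
\end{equation}
Let $\delta_k$ be the value of $\rho_0$ at $y=p_k$. Joint $k$ has length
$e^{-(1+2\eps)p_k}/\delta_k$. On it $\rho_0$ is affine in $\xi$ and connects
the two neighboring values, so that $\rho_0\le\delta_k$. Its points are
given the index $y=p_k$.

For $k\ge1$ we have $\delta_k=\exp(2p_0-(\frac12-5\eps)p_k)$. Layer $k$ and
joint $k$ have length at most $e^{-p_k/2}$, and on them
$|\partial_\xi\rho_0|\le e^{4p_0+12\eps p_k}$. The length bound also holds
for $k=0$. Since $12q\eps<1/2$, we have $\rho_0\in W^{1,q}(\Omega)$. Let
$\bu_0\in C_c^\infty(\Omega)$ be radial, with $U$ equal to a positive
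constant on the support of $\rho_0$.

Put $R(y)=R_k$ for $y\in[p_k,p_{k+1})$, so that $y\le R(y)\le y^{4/3}$.
Define
\[
 \cM^*(p)=\frac12\int_{p_0}^pR(y)\,dy,\qquad
 Q^*(p)=\int_p^\infty\frac{dy}{\sqrt{\cM^*(y)}} .
\]
Then $cp^2\le\cM^*(p)\le p^{7/3}$ for $p\ge2p_0-1$.

\begin{lemma}\label{lem:profile}
For $p\in[p_k,p_{k+1}]$,
\[
 B^{-k-1}\le Q^*(p)\le4B^{-k},\qquad
 Q^*(p)\sqrt{\cM^*(p)}\le(\tfrac12+\eps)p_{k+1}.
\]
\end{lemma}
\begin{proof}
Let $M_k=\cM^*(p_{k+1})=(\frac12+o(1))R_kp_{k+1}$. Then
\[
 \int_p^{p_{k+1}}\frac{dy}{\sqrt{\cM^*(y)}}
 =\frac4{R_k}\big(\sqrt{M_k}-\sqrt{\cM^*(p)}\big).
\]
At $p=p_k$ this equals $(2\sqrt2+o(1))B^{-k}$, which gives the first claim.
It also follows that
$Q^*\sqrt{\cM^*}\le M_k/R_k+4B^{-k-1}\sqrt{M_k}\le(\frac12+\frac3B+o(1))p_{k+1}$.
\end{proof}

Write $\cM$, $\cP$, $D$ for the quantities of the whole label interval, and
set
\[
 p(t)=2p_0+\Pi(0,t),\qquad n(t)=\max_{[0,t]}p,\qquad
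 Q=\frac{\cP}{\sqrt{\cM}},\qquad g=\frac Q{Q^*(n)}-1 .
\]
By \eqref{eq:J}, the cavity has area $e^{-p}$. We choose the initial value
of $U$ so that $g(0)=\kappa$, where $|\kappa|\le3\eps/4$. The initial
kinetic energy $\int v^2dm$ equals $Q(0)^2$, and the initial internal energy
is $o(1)$. Hence
\[
 \sup_t\int v^2dm+\int D\,dt\le C .
\]

\begin{proposition}\label{prop:cavity}
Let $p_0$ be large. Suppose that $T<T_*$ and $|g|\le\eps$ on $[0,T]$. Then
$T<1$. Moreover, if $|g(t)|\ge\eps/2$ for some $t\le T$, then $g$ keeps its
sign on $[t,T]$.
\end{proposition}

We prove this by a continuity argument. In
Lemmas~\ref{lem:geometry}--\ref{lem:close} we assume on $[0,T]$, in addition
to $|g|\le\eps$, that $p\ge n-1$ and that
\begin{equation}\label{eq:boot}
 \min\{y,n\}-\tfrac\eps2p_k\le2p_0+I\le y+(\tfrac12+\tfrac52\eps)p_{k+1}
 \qquad\text{on layer $k$ and joint $k$},
\end{equation}
for every $k$. These assumptions hold at $t=0$.

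\subsection{Geometry and motion of the liquid}
We say that $t$ belongs to \emph{stage $k$} if
$(1+\eps)p_k\le n(t)<(1+\eps)p_{k+1}$. In stage $k$, let $\cO$ be the set of
labels outside layer $k$, including joint $k$. Let $\cN$ be the set of
labels between $\cO$ and the cavity. Put $\hat U=2\cP_\cN/\cM_\cN$, which is
a weighted average of $U$ over $\cN$.

\begin{lemma}\label{lem:geometry}
At a label of index $y$ we have $s\ge\frac12e^{-y}$ and
\begin{equation}\label{eq:M}
 \cM(\xi,t)=\frac12\int_{p_0}^y\frac{R(y')\,dy'}{1+e^{y'-p}}+O(1).
\end{equation}
Moreover $\cM=(1+O(n^{-2/3}))\cM^*(n)$, $|\Pi_b|\le1$ and $|\Pi_b'|^2\le2D$.
In stage $k$,
\begin{gather}
 \cM_\cO\le\cM^*(p_k)+C\le CB^{2k}p_k^2,\qquad
 \hat U=(1+O(n^{-c}))\frac{2\cP}{\cM},\qquad
 n^{-2}\le\hat U\le\frac C{\sqrt\cM},\label{eq:Uhat}\\
 |U-\hat U|^2\le e^{-n-\sqrt n/2}D\qquad\text{on }\overline\cN.\label{eq:rigid}
\end{gather}
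\end{lemma}
\begin{proof}
On layer $k$ we have $\theta(\rho)=2p_0+I+a_k+\eps p_k-y$ and
$\sqrt y=o(p_k)$. By \eqref{eq:boot}, the points with $y\le n+\sqrt n$ lie
on the $k$th peak. For them $ds=(1+O(e^{-y}))e^{-y}|dy|$. For the other
points of the layers we use $1/\rho\le1+e^{-\theta(\rho)}$ and
$p_k\ge y^{4/5}$. Their total area is at most
\[
 \int_{n+\sqrt n}^\infty R(y)\big(e^{-y}+e^{-n-y^{4/5}/2}\big)dy
 \le e^{-n-3\sqrt n/4}.
\]
By \eqref{eq:J} and \eqref{eq:boot}, joint $j\ge1$ has area at most
\begin{equation}\label{eq:joint}
 e^{-(1+2\eps)p_j}+e^{-p_j/2-\min\{p_j,n\}},
\end{equation}
and joint $0$ has area at most $e^{-\eps p_0}$. Adding the areas gives
\[
 s=(e^{-p}+e^{-y})\big(1+O(e^{-\eps y}+e^{-\sqrt n/2})\big)
\]
on all layers and joints except joint $0$. On joint $0$ we have
$\frac12e^{-p_0}\le s=o(1)$. This proves \eqref{eq:M}, since the joints
contribute $o(1)$. In particular $\cM=\cM^*(n)+O(n^{4/3})$. The exterior
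vacuum has area $1-o(1)$, and $J=e^{-\Pi_b}$ there. This gives the bounds on
$\Pi_b$.

In stage $k$, \eqref{eq:M} gives the bound on $\cM_\cO$, while
$\cM\ge cp_kp_{k+1}$. Thus $\cM_\cO\le n^{-c}\cM$. We have
$|\cP_\cO|\le C\sqrt{\cM_\cO}$ and $n^{-o(1)}\le Q\le C$, so
\eqref{eq:Uhat} follows. The set $\cN$ contains only joints with $j\ge k+1$,
and $n\le(1+\eps)p_j$ for these. By \eqref{eq:peaks} and the area bounds
above, $\int_\cN ds/\nu\le e^{-n-\sqrt n/2}$. Now \eqref{eq:U} gives
\eqref{eq:rigid}.
\end{proof}

\begin{lemma}\label{lem:motion}
Let $\cR=\int(U-\hat U)^2s^{-2}dm$. We have $n-p=o(1)$ and
$\int_0^T\|P\|_{L^\infty}dt\le1$. For $0\le t\le t'\le T$,
\begin{gather}
 T-t\le Cn(t)^2e^{-n(t)},\qquad
 \int_t^Tn^2\cR\,d\tau\le e^{-\sqrt{n(t)}/4},\label{eq:time}\\
 \Big|\big[Q-Q^*(n)\big]_t^{t'}\Big|\le Cn(t)^{-c}\le\tfrac\eps4Q^*(n(t)).
 \label{eq:drift}
\end{gather}
\end{lemma}
\begin{proof}
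At the cavity wall $U=e^{-p}p'$. By \eqref{eq:Uhat}, \eqref{eq:rigid} and
Young's inequality,
\[
 p'\ge cn^{-2}e^n-e^{-\sqrt n/3}D .
\]
The negative variation of $p$ after time $t$ is thus at most
$Ce^{-\sqrt{n(t)}/3}$, and $n-p=o(1)$. Also, $n$ spends time at most
$Cj^2e^{-j}$ in $[j,j+1]$. This gives the bound on $T-t$.

By \eqref{eq:impulse} and \eqref{eq:light}, $\Pi\le Cn^{7/3}$. Since
$\beta\ge1/2$, we get $\rho\le Cn^5$. Summing over $j$ gives the pressure
bound. The contribution of $\cN$ to $\cR$ is at most $e^{-\sqrt n/2}\cM D$.
In stage $k$ the contribution of $\cO$ is at most
\[
 Ce^{p_k}\Big(\int v^2dm+\hat U^2\cM\Big)\le Ce^{n/(1+\eps)}.
\]
Summing over $j$ again completes the proof of \eqref{eq:time}.

From \eqref{eq:impulse} and $\cM'=\int Us^{-2}dm$ we obtain the exact identity
\begin{equation}\label{eq:Q}
 Q'=\frac{\Pi_b'-p'}{\sqrt\cM}
 +\frac1{4\sqrt\cM}\int U\Big(U-\frac{2\cP}\cM\Big)\frac{dm}{s^2}.
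\end{equation}
The term with $\Pi_b'$ has integral at most $C\sqrt{T-t}$. Since
$\cM=(1+O(p^{-2/3}))\cM^*(p)$ and $p$ has small negative variation,
\[
 -\int_t^{t'}\frac{p'}{\sqrt\cM}\,d\tau=\big[Q^*(n)\big]_t^{t'}+O(n(t)^{-2/3}).
\]
For the last term in \eqref{eq:Q}, use \eqref{eq:Uhat} and
$U\ge\frac12\hat U-(U-\hat U)^2/(2\hat U)$ to get
\[
 \Big|U\Big(U-\frac{2\cP}\cM\Big)\Big|\le Cn^{-c}\hat U^2+Cn(U-\hat U)^2,\qquad
 0\le\hat U\int\frac{dm}{s^2}\le2\cM'+n^2\cR .
\]
That term is therefore bounded in absolute value by
$C\cM^{-1-c}(2\cM'+n^2\cR)+C\cR$. Its integral is $O(n(t)^{-c})$. This
proves \eqref{eq:drift}, because $Q^*(n)\ge n^{-o(1)}$.
\end{proof}

\subsection{The liquid stays on its viscosity peak}
\begin{lemma}\label{lem:close}
On layer $k$ and joint $k$, for all $t\le T$,
\[
 \min\{y,n\}-o(p_k)\le2p_0+I\le y+(\tfrac12+2\eps)p_{k+1}.
\]
\end{lemma}
\begin{proof}
Let $\xi$ be such a label, with index $y$. Recall that $0\le\Pi-I\le1$.

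\emph{Upper bound.} Initially $F\le0$. Lemma~\ref{lem:max}(a) gives, for all
labels and times,
\begin{equation}\label{eq:oneside}
 \Pi\le\cA(\cdot,t)+1,\qquad\cP(\cdot,t)\ge-2 .
\end{equation}
Let $t_y$ be the first time at which $n\ge y+\sqrt y$, or $T$ if there is
none. We have $\partial_t\cA(\xi,t)\le Ce^y$. By \eqref{eq:time},
$\cA(\xi,\cdot)$ increases by $o(1)$ after $t_y$. By \eqref{eq:impulse},
\[
 2p_0+\cA(\xi,t_y)\le2p_0+\cA(0,t_y)=(p+\cP-\Pi_b)(t_y).
\]
Here $n(t_y)\le\max\{y+\sqrt y,2p_0\}$. Since
$\cM^*(p_{k+1}+\sqrt{p_{k+1}})=(1+o(1))\cM^*(p_{k+1})$,
Lemma~\ref{lem:profile} gives
$\cP(t_y)\le(1+\eps+o(1))(\frac12+\eps)p_{k+1}$. The upper bound follows.

\emph{Good times.} Call $t_0$ good if $|U-\hat U|\le Ce^{-\sqrt n/4}$ on
$\cN$ at that time. The time $0$ is good. The dissipation in the cavity
gives $D\ge e^{-p}|p'|^2$, so the passage of $n$ from $j$ to $j+1$ takes
time at least $ce^{-j}$. It thus contains a time with $D\le Ce^j$, which is
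good by \eqref{eq:rigid}.

Let $t_0$ be good, and put
\[
 w=\hat U(t_0),\qquad
 \Gamma(t_0)=\sup\big|\cP(\cdot,t_0)-\tfrac w2\cM(\cdot,t_0)\big| .
\]
The function $Q^*/\sqrt{\cM^*}$ decreases, so
$n^{-2}\le\hat U\le\frac32w\le1$ for $t\ge t_0$. Considering the cases $U<0$
and $U>2w$, we find $(U^2-2wU)_+\le Cn^2(U-\hat U)^2$.
Lemma~\ref{lem:max}(b) and \eqref{eq:time} give
\begin{equation}\label{eq:otherside}
 \cP(\cdot,t)\le\tfrac w2\cM(\cdot,t)+\Gamma(t_0)+3\qquad(t_0\le t\le T).
\end{equation}

We claim that $\Gamma(t_0)=o(p_j)$ if $t_0$ is in stage $j$. By the
definition of a good time,
\begin{equation}\label{eq:Gamma}
 \Gamma(t_0)\le\sup_\cO|\cP(\cdot,t_0)|+w\cM_\cO+1
 \le C\sqrt{\cM_\cO}+1\le CB^jp_j .
\end{equation}
For $j=0$ the claim follows, since $\cM_\cO\le C$. For $j\ge1$, choose a good
time $t_1$ with $n(t_1)=(1+\frac\eps2)p_j+O(1)$. It lies in stage $j-1$, so
$\Gamma(t_1)=o(p_j)$ by \eqref{eq:Gamma}. At both $t_1$ and $t_0$ we have
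$\hat U\le C(p_jp_{j+1})^{-1/2}$, and the product of this bound with
$B^{2j}p_j^2$ is $o(p_j)$. Apply \eqref{eq:otherside} starting from $t_1$,
together with \eqref{eq:oneside}. We get
$\sup_\cO|\cP(\cdot,t_0)|=o(p_j)$. The first inequality in \eqref{eq:Gamma}
now proves the claim.

\emph{Lower bound.} While $n\le y-\frac12\sqrt y$, we have
$\cM_{(0,\xi)}\le Cy^2e^{n-y}=o(1)$. Then \eqref{eq:impulse} and
\eqref{eq:light} give $2p_0+\Pi(\xi,t)=p+o(1)$, which is enough.

If $n$ exceeds $y-\frac12\sqrt y$, choose a good time $t_0$ with
$y-\sqrt y\le n(t_0)\le y-\frac12\sqrt y$, or take $t_0=0$ if
$y-\sqrt y<2p_0$. In either case $p(t_0)$ and $2p_0+\Pi(\xi,t_0)$ are at
least $y-\sqrt y-1$. Also $\Gamma(t_0)=o(p_k)$ and $w\le C/y$. By
\eqref{eq:M}, $\cM(\xi,t)-\cM(\xi,t_0)\le CR_k\sqrt y$. Since
$\cA(\xi,\cdot)$ is nondecreasing, \eqref{eq:impulse} and
\eqref{eq:otherside} yield, for $t\ge t_0$,
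\[
 \Pi(\xi,t)-\Pi(\xi,t_0)\ge-2-\big[\cP(\xi,\cdot)\big]_{t_0}^t
 \ge-5-2\Gamma(t_0)-\frac{CR_k}{\sqrt y}.
\]
The right side is $-o(p_k)$, because $R_k\le p_k^{4/3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cavity}]
For large $p_0$, Lemmas~\ref{lem:motion} and~\ref{lem:close} improve the
assumptions $p\ge n-1$ and \eqref{eq:boot} by a margin of at least $1/2$,
uniformly in the label. The functions $I$, $p$ and $n$ are uniformly
continuous on compact time intervals. The assumptions therefore hold on all
of $[0,T]$. Now \eqref{eq:time} gives $T<1$, and \eqref{eq:drift} gives the
assertion on the sign.
\end{proof}

\section{Proofs of Theorems~\ref{thm:bounded} and~\ref{thm:threshold}}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Take $\nu$ and the data from Section~\ref{sec:shell}. Suppose that
$T_*>2m_0$. By Proposition~\ref{prop:cascade} and Lemma~\ref{lem:reduce}(c),
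at the time $t_k<2m_0$ the shell $\cS_k$ lies in $\{s\le17V_k\}$. Its mass
is $R_kV_k$, so
\[
 \|\rho(t_k)\|_{L^\infty}\ge R_k/9\longrightarrow\infty .
\]
This contradicts \eqref{eq:class} on $[0,2m_0]$. Hence $T_*\le2m_0$, and
Lemma~\ref{lem:local} gives \eqref{eq:blowup}.

Undo the normalization of Section~\ref{sec:pre} with
$\nu_0=2\mu+\lambda_0$. The bulk viscosity becomes $\lambda_0+b$ with
$b=\nu_0(\nu-1)$, which does not depend on $\eta$, $R_0$ or $\delta$. The
energy is at most $CN^6/R_0$, and $m_0\le R_0\delta$. Both are arbitrarily
small when $R_0$ is large and $\delta$ is then taken small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Part (i) follows from Proposition~\ref{prop:upper} and
Lemma~\ref{lem:local}.

For (ii), apply Section~\ref{sec:cavity} with $\max\{\beta,1/2\}$ in place of
$\beta$, and use $\nu_0=2\mu+2$. The resulting bulk viscosity satisfies
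$\lambda=\nu_0\nu-2\mu\ge2\nu\ge\rho^\beta$. Suppose that, in the normalized
variables, $T_*>1$ for every $\kappa\in[-3\eps/4,3\eps/4]$. By
Lemma~\ref{lem:local}, the function $g=g_\kappa(t)$ is continuous in
$(\kappa,t)$ for $t\le1$. By Proposition~\ref{prop:cavity}, there is a first
time $T_\kappa<1$ at which $|g_\kappa|=\eps$.

The sign of $g_\kappa(T_\kappa)$ is locally constant in $\kappa$. Indeed,
choose $t<T_\kappa$ with $|g_\kappa(t)|>\eps/2$. For $\kappa'$ near $\kappa$
we have $t<T_{\kappa'}$ and $|g_{\kappa'}(t)|>\eps/2$, with the same sign.
Proposition~\ref{prop:cavity} carries this sign to the time $T_{\kappa'}$.
The same proposition, applied with $t=0$, shows that the sign is negative
for $\kappa=-3\eps/4$ and positive for $\kappa=3\eps/4$. This contradicts
the connectedness of the interval. Hence $T_*\le1$ for some $\kappa$, and
that solution blows up by Lemma~\ref{lem:local}.
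\end{proof}

\end{document}
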